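\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,thmtools,thm-restate,xspace,hyperref}
\declaretheorem{theorem}
\declaretheorem[sibling=theorem]{lemma}
\declaretheorem[sibling=theorem]{corollary}
\declaretheorem[sibling=theorem]{proposition}
\declaretheorem[sibling=theorem,style=definition]{definition}
\newcommand{\CONGEST}{\textsf{CONGEST}\xspace}
\newcommand{\LOCAL}{\textsf{LOCAL}\xspace}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\poly}{poly}
\DeclareMathOperator{\ov}{ov}
\DeclareMathOperator{\vol}{vol}

\title{Deterministic Edge Coloring with Few Colors\\ in Logarithmic Time}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
For every constant $\eps>0$, we give a deterministic \CONGEST algorithm that colors the edges of any $n$-node graph of maximum degree $\Delta$ with $\max\{(1+\eps)\Delta,\Delta+2\}$ colors in $O(\log n)$ rounds. As a function of $n$ this is optimal, even in the \LOCAL model. The previous bound was $(1+\eps)\Delta+O(\sqrt{\log n})$ colors in $\tilde O(\log^{2.5}n+\log^2\Delta\log n)$ rounds [Blikstad, Maus, de Vos; 2026].

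It follows that $(2\Delta-1)$-edge coloring takes $O(\log n)$ rounds for all $\Delta$. The best bound in terms of $n$ was $\tilde O(\log^{5/3}n)$, and it required unbounded messages.

The proof has two parts. The first is a one-round color reduction in which each endpoint of an edge approves most of the edge's candidate colors. It gives an $O(\Delta)$-edge coloring in $O(\log^*n)$ rounds, and it reduces the main problem to constant degree. The second is an $O(\log n)$-round algorithm for $(\Delta+2)$-edge coloring of bounded-degree graphs, where this running time was previously known only with $3\Delta/2$ colors or for bipartite graphs.
\end{abstract}

\section{Introduction}

An edge coloring of a graph gives different colors to edges that share an endpoint. We study how quickly a network can color its own edges without randomness. In the \CONGEST model, the $n$ nodes of the graph work in synchronous rounds, and in each round an edge carries $O(\log n)$ bits in each direction. The \LOCAL model~\cite{Linial} places no limit on message size.

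\paragraph{The greedy palette.}
With $2\Delta-1$ colors, where $\Delta$ is the maximum degree, any partial coloring can be completed. Fischer, Ghaffari, and Kuhn~\cite{FGK} gave the first deterministic polylogarithmic algorithm for this palette. The best \LOCAL bounds are now $\tilde O(\log^{5/3}n)$~\cite{GG} and $O(\log^{12}\Delta+\log^*n)$~\cite{BBKO}, where $\tilde O(f)$ stands for $O(f\poly\log f)$.

\paragraph{Below the greedy palette.}
Vizing~\cite{Vizing} proved that $\Delta+1$ colors suffice. For deterministic distributed algorithms, however, even $2\Delta-2$ colors require $\Omega(\log_\Delta n)$ rounds~\cite{CHLPU}. Blikstad, Maus, and de Vos~\cite{BMV} obtained the first polylogarithmic deterministic \CONGEST algorithm in this regime by derandomizing an online algorithm. It uses $(1+\eps)\Delta+O(\sqrt{\log n})$ colors and $\tilde O(\log^{2.5}n+\log^2\Delta\log n)$ rounds. Brandt, Narayanan, and Nolin~\cite{BNN} then reached $\Delta+1$ colors in $\tilde O(\poly(\Delta)\log^5n)$ \CONGEST rounds.

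Logarithmic running time has so far required both the \LOCAL model and small degrees. There, $3\Delta/2$ colors take $O(\Delta^2\log n)$ rounds~\cite{BMNSU}, and $\Delta+1$ colors take $O(f(\Delta)\log n)$ rounds on bipartite graphs, for some function $f$~\cite{BBN}. This leaves a natural question.

\begin{center}
\emph{Can $(1+\eps)\Delta$ colors be reached deterministically in $O(\log n)$ rounds,\\ with small messages and however large the degree is?}
\end{center}

\subsection{Our Contributions}

\paragraph{Contribution 1: Logarithmic time for all degrees.}
We show that the answer is yes as soon as $\Delta\ge2/\eps$, and that $\Delta+2$ colors suffice for smaller $\Delta$.

\begin{restatable}{theorem}{thmMain}\label{thm:main}
For every constant $\eps>0$, a deterministic \CONGEST algorithm colors the edges of every $n$-node graph of maximum degree $\Delta$ with at most $\max\{(1+\eps)\Delta,\Delta+2\}$ colors in $O(\log n)$ rounds. The hidden constant does not depend on $\Delta$.
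\end{restatable}

For $\eps<1$ the bound $O(\log n)$ is optimal, by the lower bound of~\cite{CHLPU} for a large constant $\Delta$. The theorem is also new in \LOCAL, where the best bound for $(1+\eps)\Delta+O(\sqrt{\log n})$ colors was $\tilde O(\log^2n)$ (see~\cite{BMV,CD}). It improves the known bounds for larger palettes as well.

\begin{restatable}{corollary}{corGreedy}\label{cor:greedy}
A $(2\Delta-1)$-edge coloring can be computed deterministically in $O(\log n)$ \CONGEST rounds. If $\Delta\ge4$, so can a $(2\Delta-2)$-edge coloring.
\end{restatable}

In terms of $n$, the best bound for either palette was $\tilde O(\log^{5/3}n)$ in \LOCAL~\cite{GG,JMS}. The best bound in \CONGEST was that of~\cite{BMV}.

\paragraph{Contribution 2: One color more than Vizing on bounded-degree graphs.}
For constant $\Delta$ we use a single color beyond Vizing's bound, and we can make that color as rare as we like.

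\begin{restatable}{theorem}{thmBounded}\label{thm:bounded}
For all constants $\Delta$ and $\rho\ge0$, a deterministic \CONGEST algorithm computes a $(\Delta+2)$-edge coloring of every graph of maximum degree $\Delta$ in $O(\log n)$ rounds. Any two edges of the last color are at distance more than $\rho$.
\end{restatable}

\paragraph{Contribution 3: A linear palette in \boldmath$O(\log^*n)$ rounds.}
Our treatment of large degrees begins with the following theorem. The fastest earlier deterministic algorithm for $O(\Delta)$ colors took $\poly\log\Delta+O(\log^*n)$ rounds, with a smaller constant in the palette~\cite{BBKO}.

\begin{restatable}{theorem}{thmLinear}\label{thm:linear}
For every $\Delta$, an edge coloring with at most $1500\Delta$ colors can be computed deterministically in $O(\log^*n)$ \CONGEST rounds.
\end{restatable}

\paragraph{What remains open.}
We do not reach $\Delta+1$ colors. Whether this is possible in $O(\log n)$ rounds on bounded-degree graphs is asked in~\cite{BD,BBN}. By our reduction, a positive answer in \CONGEST would turn the palette of Theorem~\ref{thm:main} into $\lceil(1+\eps)\Delta\rceil$ for all $\Delta$. For growing $\Delta$, a factor $\log\Delta$ remains between our bound and the lower bound. Finally, the constant in Theorem~\ref{thm:main} is an iterated exponential in $1/\eps$.

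\paragraph{Outline.}
Section~\ref{sec:overview} fixes the tools and explains the ideas. Section~\ref{sec:linear} proves Theorem~\ref{thm:linear}, and Section~\ref{sec:reduction} reduces the degree to a constant. Section~\ref{sec:bounded} proves Theorem~\ref{thm:bounded}, and Section~\ref{sec:main} combines the two parts. The appendices contain further related work and proofs of the splitting tools.

\section{Background and Technical Overview}\label{sec:overview}

\subsection{Conventions and Degree Splitting}

The input graph $G=(V,E)$ is simple. Nodes have distinct $O(\log n)$-bit identifiers and know $n$ and $\Delta$, where $\Delta$ need only be an upper bound on the degrees. As usual, local computation is free. All algorithms are deterministic and run in \CONGEST. Algorithms on edge-disjoint subgraphs can run at the same time, since each uses only its own edges. We write $[k]=\{1,\dots,k\}$.

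We use two known forms of degree splitting~\cite{GS,GHKMSU}, whose \CONGEST versions appear in~\cite[Appendix~B]{BMV}. Appendix~\ref{app:splitting} proves them in the form we need. Every edge of a multigraph has two \emph{ends}, and a loop has both ends at one vertex.

\begin{restatable}{lemma}{lemClaim}\label{lem:claim}
In a multigraph with $n^{O(1)}$ vertices and edges, every vertex $v$ can claim $\lfloor\deg(v)/3\rfloor$ of the edge ends at $v$ in $O(\log n)$ rounds, so that no edge has both ends claimed.
\end{restatable}

\begin{restatable}{lemma}{lemSample}\label{lem:sample}
Let $\eta\in(0,1]$ and $p=2^{-j}$ be constants, where $j\ge1$ is an integer. In $O(\log n)$ rounds one can select a set $F$ of edges with $|\deg_F(v)-p\deg(v)|\le\eta p\deg(v)+6$ for every vertex $v$.
\end{restatable}

The logarithmic part of our running time comes from a constant number of successive calls to these lemmas.

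\subsection{Large Degrees: Approving Most Candidates}

The usual way to reach small degree is to halve it $\log\Delta$ times, each time with accuracy about $1/\log\Delta$. This is the source of the term $\log^2\Delta\log n$ in earlier bounds. We avoid the recursion.

Suppose that the edges are properly colored from a large palette. Hash each color to $m$ candidate colors in a smaller palette. If the hash functions expand, a vertex can give each incident edge two thirds of its candidates without giving any candidate twice. The two endpoints of an edge choose independently, but their choices must intersect. Any candidate in the intersection is a safe new color. Iterating this round gives Theorem~\ref{thm:linear}. The use of intersecting majorities in an expander goes back to the shared-memory simulation of Upfal and Wigderson~\cite{UW}, and a similar assignment of private neighbors appears in~\cite{BMRV}. The iteration is in the style of Linial~\cite{Linial}.

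Once the palette has size $O(\Delta)$, a constant number of hash functions suffices. We then hash to buckets of large constant capacity, which can be filled almost completely. Each edge obtains a constant number of buckets that both endpoints approve. A constant number of calls to Lemma~\ref{lem:sample} removes a small fraction of the edges from these buckets, and we repeat with new approvals.

\subsection{Small Degrees: Making the Uncolored Edges Sparse}

Vizing's argument colors an edge by exchanging two colors along a path. A path that is too long can be cut by giving up one of its edges, as in~\cite{CLP,SV}. The difficulty is that there are many exchanges, and that they interfere. If we run only distant ones together, the number of steps grows with the path length, and the cuts accumulate.

We use two observations. First, if all edges at a vertex are left uncolored, as in the proof of Vizing's theorem in~\cite{EFK}, then its progress depends only on the colors missing at its neighbors. Other paths can disturb it only through their two ends, so the number of conflicts does not depend on the path length. Second, we need not serve every vertex at once. It is enough to serve one vertex in each ball that contains many unfinished ones, and Lemma~\ref{lem:claim} makes such a choice without conflicts.

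The number of steps is therefore fixed before the path length is chosen, which lets us keep all cuts far apart. In the end, every ball of a prescribed radius contains at most $N$ uncolored edges, where $N$ does not depend on the radius. A purely local procedure then moves these edges apart.

\section{A Linear Palette from Approvals}\label{sec:linear}

\subsection{Spreading Families}

Consider functions $h_1,\dots,h_m\colon[q]\to[B]$ and an integer \emph{capacity} $D\ge1$. A \emph{slot} is a pair $(s,b)\in[m]\times[B]$. The \emph{overflow} of a set $S\subseteq[q]$ is
\[
\ov(S)=\sum_{(s,b)}\max\{0,\;|S\cap h_s^{-1}(b)|-D\}.
\]

\begin{definition}
Let $0<\delta<1$ with $\delta m$ an integer. The family $h_1,\dots,h_m$ is \emph{$(\Delta,D,\delta)$-spreading} if $\ov(S)\le\delta m|S|$ whenever $|S|\le\Delta$.
\end{definition}

\begin{lemma}\label{lem:approve}
Let $\psi\colon E\to[q]$ be a proper edge coloring of a graph of maximum degree $\Delta$, and let $h_1,\dots,h_m$ be $(\Delta,D,\delta)$-spreading. In one round with $m$-bit messages, every edge $e$ can obtain a set $I(e)\subseteq[m]$ such that
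\begin{enumerate}
\item $|I(e)|\ge(1-2\delta)m$, and
\item for every vertex $v$ and slot $(s,b)$, at most $D$ edges $e$ at $v$ have $s\in I(e)$ and $h_s(\psi(e))=b$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $S$ be the set of colors at a vertex $v$. The vertex builds the following flow network. The source sends an arc of capacity $(1-\delta)m$ to each $c\in S$. Each $c$ sends an arc of capacity $1$ to each of the slots $(s,h_s(c))$. Each slot sends an arc of capacity $D$ to the sink. A cut whose source side meets $S$ in $S'$ has capacity at least
\[
(1-\delta)m|S\setminus S'|+\sum_{(s,b)}\min\{D,|S'\cap h_s^{-1}(b)|\}.
\]
The sum equals $m|S'|-\ov(S')\ge(1-\delta)m|S'|$. So an integral flow saturates all arcs at the source.

The vertex $v$ \emph{approves} $s$ for its edge of color $c$ if this flow uses the arc from $c$ to $(s,h_s(c))$. It approves $(1-\delta)m$ indices for each edge and uses each slot at most $D$ times. The endpoints of $e$ exchange their approvals, and $I(e)$ is the intersection.
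\end{proof}

\begin{lemma}\label{lem:families}
\leavevmode
\begin{enumerate}
\item[(a)] For $q\ge\Delta$ there is a $(\Delta,1,1/3)$-spreading family with $B=33\Delta$ and $m=3\lceil\log_2(eq/\Delta)\rceil$.
\item[(b)] Let $\kappa\ge1$, and let $\delta\le1/2$ be a power of two. There are a power of two $m$ and a number $D_0$, depending only on $\delta$ and $\kappa$, with the following property. Whenever $\Delta\ge D\ge D_0$ and $q\le\kappa\Delta$, there is a $(\Delta,D,\delta)$-spreading family of $m$ functions with $B=\lceil\Delta/D\rceil$.
\end{enumerate}
\end{lemma}

\begin{proof}
Choose all values $h_s(c)$ independently and uniformly, and put $k=\delta m$. There are at most $(eq/t)^t$ sets $S$ of size $t$. We show that, for each $1\le t\le\Delta$, the probability that one of them has $\ov(S)>kt$ is at most $4^{-t}$. These bounds sum to less than $1$.

Fix $S$ and reveal its $mt$ hash values one at a time. The overflow counts the values that land in a slot already holding at least $D$ of them. For each $s$ there are at most $t/D$ such slots, so each value is counted with conditional probability at most $t/(DB)$. Hence
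\begin{equation}\label{eq:tail}
\Pr[\ov(S)\ge kt]\le\binom{mt}{kt}\Bigl(\frac t{DB}\Bigr)^{kt}\le\Bigl(\frac{et}{\delta DB}\Bigr)^{kt}.
\end{equation}

(a) Since $3e/33<1/4$, the bound~\eqref{eq:tail} is at most $(t/\Delta)^t4^{-kt}$. The union bound gives $(eq/\Delta)^t4^{-kt}\le2^{-kt}\le4^{-t}$, because $k=\lceil\log_2(eq/\Delta)\rceil\ge2$.

(b) Put $\gamma=\delta/(4e)$ and $D_0=8/(\gamma\delta^2)$. Choose a power of two $m\ge1/\delta$ with
\[
(e\kappa/\gamma)\exp(-\delta^2m/2)\le1/4.
\]
If $t\le\gamma\Delta$, then $DB\ge\Delta$ shows that~\eqref{eq:tail} is at most $(t/(\gamma\Delta))^t4^{-kt}$. The union bound gives $(e\kappa/\gamma)^t4^{-kt}\le4^{-t}$.

Now let $\gamma\Delta<t\le\Delta$. The number of values in a slot is binomial with mean $t/B\le D$ and variance at most $t/B$. So the slot contributes at most $\sqrt{t/B}$ to the expected overflow. Using $B\le2\Delta/D$, we get
\[
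\mathbb E[\ov(S)]\le mt\sqrt{B/t}\le mt\sqrt{2/(\gamma D)}\le\delta mt/2.
\]
McDiarmid's inequality~\cite{McD} says that a function of $a$ independent variables, each of which affects it by at most $1$, exceeds its mean by $\lambda$ with probability at most $\exp(-2\lambda^2/a)$. With $a=mt$ it gives $\Pr[\ov(S)>kt]\le\exp(-\delta^2mt/2)$. There are at most $(e\kappa/\gamma)^t$ sets of size $t$, so the union bound again gives $4^{-t}$.
\end{proof}

Whenever an algorithm needs such a family, all nodes take the lexicographically first one with the given parameters. This requires no communication.

\subsection{Proof of Theorem~\ref{thm:linear}}

\thmLinear*

\begin{proof}
The identifiers of the endpoints give a proper edge coloring $\psi$ with $q=n^{O(1)}$ colors. While $q>1500\Delta$, apply Lemma~\ref{lem:approve} with the family of Lemma~\ref{lem:families}(a). The messages have $m=O(\log n)$ bits. Every set $I(e)$ is nonempty, and $e$ takes the new color $(s,h_s(\psi(e)))$, where $s=\min I(e)$. The new coloring is proper by the second property in Lemma~\ref{lem:approve}, since $D=1$.

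One round thus replaces $x=q/\Delta$ by $99\lceil\log_2(ex)\rceil$. This is $O(\log x)$, and it is less than $x-200$ when $x>1500$. So the process stops after $O(\log^*n)$ rounds.
\end{proof}

\section{Reducing the Degree to a Constant}\label{sec:reduction}

\begin{theorem}\label{thm:reduction}
For every constant $\eps\in(0,1)$ there are integers $d\ge1/\eps$ and $\Delta_0$ with the following property. If $\Delta\ge\Delta_0$, then in $O(\log n)$ rounds the edges can be partitioned into at most $(1+\eps)\Delta/d$ subgraphs of maximum degree at most $d$.
\end{theorem}

\begin{proof}
Let $\delta\le\eps/1512$ be a power of two. Take $m$ and $D_0$ from Lemma~\ref{lem:families}(b) with $\kappa=1500/\delta$, and put $p=\delta/m$. Choose a power of two $D\ge D_0$ with $\delta pD\ge6$. Set
\[
d=(1+2\delta)pD,\qquad\Delta_0=D/\delta^2.
\]
Both are integers, and $1/\eps\le d\le D$.

First compute a proper coloring $\psi$ with $1500\Delta$ colors by Theorem~\ref{thm:linear}. We then remove edges in \emph{epochs}. We maintain an integer upper bound $\Lambda$ on the degree of the remaining graph, starting with $\Lambda=\Delta$, and run an epoch as long as $\Lambda\ge\delta\Delta$. In particular, $\Lambda\ge D/\delta$ and $1500\Delta\le\kappa\Lambda$ in every epoch.

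\smallskip\noindent\textbf{One epoch.}
Take a $(\Lambda,D,\delta)$-spreading family with $B=\lceil\Lambda/D\rceil\le(1+\delta)\Lambda/D$. Compute the sets $I(e)$ of Lemma~\ref{lem:approve} in the remaining graph. Then do the following for $s=1,\dots,m$ in turn.
\begin{enumerate}
\item For $b\in[B]$, let $H_{s,b}$ consist of the edges $e$ that have not yet been removed and satisfy $s\in I(e)$ and $h_s(\psi(e))=b$. These $B$ graphs are edge-disjoint and have maximum degree at most $D$.
\item Apply Lemma~\ref{lem:sample} with parameters $p$ and $\eta=\delta$ to all of them in parallel. Remove the selected sets $F_{s,b}$ and make each of them a part of the partition.
\end{enumerate}
Every part has maximum degree at most $(1+\delta)pD+6\le d$. The number of parts in the epoch is
\begin{equation}\label{eq:parts}
mB\le(1+\delta)m\Lambda/D=(1+\delta)(1+2\delta)\,\delta\Lambda/d.
\end{equation}

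\smallskip\noindent\textbf{The degree drops.}
Suppose that $x$ edges remain at a vertex $v$ after the epoch. Each of them belonged to one of the graphs $H_{s,b}$ for every $s\in I(e)$. Hence $\sum_{s,b}\deg_{H_{s,b}}(v)\ge(1-2\delta)mx$. By Lemma~\ref{lem:sample}, the number of edges removed at $v$ is at least
\[
(1-\delta)p(1-2\delta)mx-6mB\ge(\delta-3\delta^2)x-2\delta^2\Lambda,
\]
where we used $6mB\le\delta pD\cdot2m\Lambda/D=2\delta^2\Lambda$. The removed and remaining edges at $v$ number at most $\Lambda$ in total, so
\[
x\le\frac{1+2\delta^2}{1+\delta-3\delta^2}\,\Lambda\le(1-\delta+6\delta^2)\Lambda.
\]
We continue with $\Lambda'=\lfloor(1-\delta+6\delta^2)\Lambda\rfloor$. Since $\Lambda-\Lambda'\ge\delta(1-6\delta)\Lambda$, the quantity in~\eqref{eq:parts} is at most $(1+11\delta)(\Lambda-\Lambda')/d$. Summing over all epochs gives at most $(1+11\delta)\Delta/d$ parts.

\smallskip\noindent\textbf{The remaining edges.}
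After the last epoch, the maximum degree is less than $\delta\Delta$. Theorem~\ref{thm:linear} colors the remaining graph with at most $1500\delta\Delta$ colors. Grouping these colors $d$ at a time gives at most $1501\delta\Delta/d$ more parts, because $\delta\Delta\ge d$. The total is at most $(1+1512\delta)\Delta/d\le(1+\eps)\Delta/d$.

\smallskip\noindent\textbf{Round complexity.}
There are $O(\delta^{-1}\log\delta^{-1})$ epochs, each with $m$ successive calls to Lemma~\ref{lem:sample}. All these parameters depend only on $\eps$, so the algorithm takes $O(\log n)$ rounds.
\end{proof}

\section{\boldmath$(\Delta+2)$-Edge Coloring of Bounded-Degree Graphs}\label{sec:bounded}

In this section $\Delta$ is a constant, and ``constant'' means independent of $n$. Distances are measured in $G$. The distance between two edges, or between an edge and a vertex, is the least distance between their vertices. Let $\vol(r)$ be a function of $\Delta$ and $r$ that bounds both the number of vertices and the number of edges within distance $r$ of any vertex or edge.

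Since degrees are bounded, every node can learn the $O(\log n)$-bit states of all nodes within a constant distance in $O(1)$ rounds. Also, a graph of constant maximum degree $C$ can be vertex colored with $C+1$ colors in $O(\log^*n)$ rounds~\cite{Linial}. We apply this to powers of $G$ and to line graphs.

We work with proper partial edge colorings from $[\Delta+1]$. A vertex \emph{misses} a color if none of its edges has that color. The edges of colors $\alpha$ and $\beta$ form a spanning subgraph whose components are cycles and paths. We call the latter \emph{$\alpha\beta$-paths}; they may be single vertices. A vertex that misses $\alpha$ or $\beta$ is an end of an $\alpha\beta$-path. To \emph{flip} the path is to exchange $\alpha$ and $\beta$ on it. A flip keeps the coloring proper and exchanges $\alpha$ and $\beta$ in the sets of missing colors along the path. These sets change only at the ends of the path.

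\subsection{Thinning and Fans}

The first lemma resolves conflicts while keeping a fixed fraction of every given set. Sinkless orientation serves a related purpose in~\cite{BBN}, where it keeps exceptional vertices far apart.

\begin{lemma}\label{lem:thin}
Suppose that each node hosts a constant number of \emph{items}, and that the items are partitioned into \emph{pools}. Some pairs of items are in \emph{conflict}, and each item is in at most $C$ conflicts, for a constant $C\ge1$. Items that share a pool or a conflict are hosted within constant distance of each other. Then in $O(\log n)$ rounds we can discard items so that no conflict remains and every pool of size $x$ keeps at least $\lfloor x/9^C\rfloor$ items.
\end{lemma}

\begin{proof}
Edge color the conflict graph with $2C-1$ colors, and process these matchings in turn. For a given matching, form a multigraph whose vertices are the pools and whose edges are the conflicts of the matching between remaining items. The ends of the edges are thus distinct items. Apply Lemma~\ref{lem:claim} and discard every item that is an unclaimed end. This removes all conflicts of the matching.

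A pool with $x$ items, of which $y$ are ends, keeps $x-y+\lfloor y/3\rfloor\ge\lfloor x/3\rfloor$ items. Fewer than $2C$ repetitions give the stated bound. Each pool is simulated by one of its hosts. Distances and degrees are bounded, so a round on the multigraph takes $O(1)$ rounds in $G$.
\end{proof}

The distances in Lemma~\ref{lem:thin} affect only the running time, and not the factor $9^C$. The next lemma is Vizing's fan argument~\cite{Vizing}, stated in terms of lists alone.

\begin{lemma}\label{lem:fan}
Let $|U|\le\Delta$, and let each $u\in U$ have a list $A(u)$ of two colors from $[\Delta+1]$. Let $\nu$ be the largest number of elements of $U$ that can be assigned distinct colors from their lists. If $\nu<|U|$, then there are colors $\alpha\ne\beta$ and distinct $x,y,z\in U$, all with $\beta$ in their lists, such that the following holds. Exchanging $\alpha$ and $\beta$ in the lists of a set $W\subseteq U$ increases $\nu$ whenever
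\[
\text{(i) } x\in W\text{ and }y\notin W,\qquad\text{or}\qquad\text{(ii) } z\in W\text{ and }x,y\notin W.
\]
\end{lemma}

\begin{proof}
Fix a maximum assignment, an unassigned element $u_0$, an unused color $\alpha$, and a color $c_1\in A(u_0)$. Suppose that $c_1,\dots,c_l$ have been defined and are distinct. Then $c_l$ is assigned to some element $u_l$. Otherwise, giving $c_{h+1}$ to $u_h$ for all $h<l$ would enlarge the assignment. Let $c_{l+1}$ be the other color in $A(u_l)$.

Stop at the first repetition $c_{j+1}=c_i$, where $1\le i<j$. Put $\beta=c_i$ and $(x,y,z)=(u_{i-1},u_i,u_j)$. In case (i), give $c_{h+1}$ to $u_h$ for all $h<i-1$, and give $\alpha$ to $x$. In case (ii), give $c_{h+1}$ to $u_h$ for all $h<j$, and give $\alpha$ to $z$. All other elements keep their colors.

In both cases the colors are distinct and one more element is assigned. The color $\alpha$ goes to an element of $W$ whose list contained $\beta$. The color $\beta$ goes to an element outside $W$, namely $y$ in case (i) and $x$ in case (ii). The exchange affects no other color.
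\end{proof}

We call $(\alpha,\beta,x,y,z)$ a \emph{certificate}. In our applications, $A(u)$ consists of colors missing at the vertex $u$. Then $x,y,z$ are ends of $\alpha\beta$-paths, and no such path contains all three. Define the \emph{path of the certificate} to be the $\alpha\beta$-path of $x$ if this path avoids $y$, and the $\alpha\beta$-path of $z$ otherwise. Flip it, and exchange $\alpha$ and $\beta$ in the lists of the elements of $U$ on it. The lists still consist of missing colors, and $\nu$ increases.

\subsection{Making the Uncolored Edges Sparse}

\begin{proposition}\label{prop:sparse}
There is a number $N$, depending only on $\Delta$, with the following property. For every constant $r$, we can compute in $O(\log n)$ rounds a proper partial coloring from $[\Delta+1]$ in which at most $N$ uncolored edges lie within distance $r$ of any vertex.
\end{proposition}

\begin{proof}
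Put
\[
C=4\Delta^2,\qquad J=\Delta\binom{\Delta+1}2,\qquad M=9^{C(J+1)},\qquad N=\Delta M+1.
\]
We maintain a set $T$ of \emph{pending} vertices and a set $X$ of \emph{cut} edges. The uncolored edges are exactly the cut edges and the edges with a pending endpoint. Initially $T=V$ and $X=\emptyset$. The set $T$ only shrinks, and only colored edges are cut, so a cut edge never has a pending endpoint. Any two cut edges will be at distance more than $2r$.

\smallskip\noindent\textbf{The schedule.}
Color the vertices with $g$ colors so that vertices of the same color are at distance more than $2r+2$. Here $g$ depends only on $\Delta$ and $r$. For each of these colors, run $\vol(r+1)$ \emph{phases}. At the start of a phase, each vertex of the current color inspects its ball of radius $r+1$. If the ball contains at least $M$ pending vertices, they form a pool. These pools are disjoint.

We will show that a phase removes at least one vertex of every pool from $T$. After all phases, every ball of radius $r+1$ therefore contains fewer than $M$ pending vertices. Within distance $r$ of a vertex there are then at most $\Delta M$ edges with a pending endpoint and at most one cut edge, which proves the bound $N$.

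Each phase has $J$ \emph{steps}. The total number of steps is $K=g\vol(r+1)J$. Only now do we choose the path length $L$:
\[
w=K\vol(2r)+1,\qquad R=w+4r,\qquad L=w\cdot9^{\vol(R)}.
\]

\smallskip\noindent\textbf{Cutting long paths.}
Each step belongs to a pair $\{\alpha,\beta\}$ of colors. It begins by cutting every $\alpha\beta$-path with at least $2L$ edges twice, once among its first $L$ edges and once among its last $L$ edges. We choose the cuts so that those made in the same step are at distance more than $R$.

Call an edge \emph{free} if its distance to every earlier cut edge exceeds $2r$. We claim that any $w$ consecutive edges of a path include a free one. Two cut edges within distance $2r$ of this subpath are within distance $R$ of each other, so they come from different steps. There are thus at most $K$ of them, and they prevent at most $K\vol(2r)<w$ edges from being free. This proves the claim.

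Each end segment of $L$ edges therefore contains at least $9^{\vol(R)}$ free edges. The end segments are edge-disjoint, and an end of a path can recognize its segment by exploring $2L$ edges. Apply Lemma~\ref{lem:thin} with one pool of free edges for each end segment, and with conflicts between edges at distance at most $R$. Cut one surviving edge of each pool.

Both distance conditions on $X$ are preserved. Moreover, every vertex that missed $\alpha$ or $\beta$ before the cuts now lies on an $\alpha\beta$-path with fewer than $2L$ edges. Cutting only adds missing colors.

\smallskip\noindent\textbf{One phase.}
Call the pending vertices in the pools of the phase \emph{candidates}. A discarded candidate remains pending and takes no further part in the phase. First use Lemma~\ref{lem:thin}, with bound $C$, to make the candidates pairwise at distance at least $3$.

For a candidate $v$, let $U_v$ be its set of neighbors outside $T$. Each $u\in U_v$ has an uncolored edge to $v$, so it misses at least two colors. Choose two of them as $A(u)$, and let $\nu_v$ be the quantity $\nu$ of Lemma~\ref{lem:fan} for these lists. While $\nu_v<|U_v|$, the candidate holds a certificate, which it replaces only when it flips a path.

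We sweep $\Delta$ times through all pairs of colors, making $J$ steps. The step for $\{\alpha,\beta\}$ is as follows.
\begin{enumerate}
\item Cut the long $\alpha\beta$-paths as described above.
\item Every candidate $v$ whose certificate uses this pair finds the path $P_v$ of its certificate. This takes $O(1)$ rounds, since the paths of $x$, $y$, and $z$ have fewer than $2L$ edges.
\item Declare distinct candidates $v$ and $v'$ to be in conflict if an end of $P_v$ is adjacent to $v'$ in $G$, or vice versa. Apply Lemma~\ref{lem:thin} to the pools of the phase.
\item Every surviving candidate that found a path flips it and updates its lists.
\end{enumerate}

In item 3, the path $P_v$ causes at most $2\Delta$ conflicts for $v$. Each neighbor of $v$ is an end of at most one $\alpha\beta$-path. Such a path is chosen by at most $2\Delta$ candidates, because a candidate is adjacent to an end of its path. So $v$ is in at most $2\Delta+2\Delta^2\le C$ conflicts.

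Two candidates that choose the same path are in conflict. The flipped paths are therefore distinct components, and the coloring stays proper. Furthermore, if $v$ survives, no path flipped by another candidate has an end in $U_v$. So the lists of $v$ continue to consist of missing colors. They change only through the flips of $v$ itself, each of which increases $\nu_v$.

A surviving candidate with $\nu_v<|U_v|$ at the start of a sweep thus flips at least once during that sweep. After $\Delta$ sweeps, every survivor has $\nu_v=|U_v|$. It colors its edges to $U_v$ with distinct colors from the lists and leaves $T$. The survivors can do this simultaneously, as they are at distance at least $3$. The pools were thinned $J+1$ times, each time by a factor $9^C$. By the choice of $M$, every pool has a survivor.

\smallskip\noindent\textbf{Round complexity.}
All parameters are constants. The algorithm makes a constant number of calls to Lemma~\ref{lem:thin}, and everything else takes $O(\log^*n)$ rounds.
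\end{proof}

\subsection{Proof of Theorem~\ref{thm:bounded}}

\thmBounded*

\begin{proof}
We may assume that $\rho$ is an integer. Take $N$ from Proposition~\ref{prop:sparse}, and put
\[
\ell=N\vol(\rho)+1,\qquad r=2\ell+\rho+2.
\]
This choice is possible because $N$ does not depend on $r$. Apply the proposition, and call the edges that it leaves uncolored \emph{original}. We process each original edge once. We color it and uncolor at most one other edge, its \emph{replacement}.

\smallskip\noindent\textbf{Processing an original edge $vu_0$.}
Let $U$ consist of $u_0$ and the vertices joined to $v$ by a colored edge. Temporarily uncolor all edges at $v$. Give each $u\in U$ a list of two missing colors, which for $u\ne u_0$ includes the former color of $uv$. Then $\nu\ge|U|-1$.

If $\nu<|U|$, take a certificate $(\alpha,\beta,x,y,z)$. Let $P$ be the $\alpha\beta$-path of $x$, unless this path has at most $\ell$ edges and contains $y$. In that case let $P$ be the $\alpha\beta$-path of $z$. If $P$ has at most $\ell$ edges, flip it. Otherwise, uncolor one of its first $\ell$ edges, counted from $x$ or $z$ respectively, and flip the piece before that edge. The uncolored edge is the replacement. Apart from its first vertex, the flipped piece consists of inner vertices of $P$, and none of these is $x$, $y$, or $z$.

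In every case, condition (i) or (ii) of Lemma~\ref{lem:fan} holds. So after updating the lists we have $\nu=|U|$, and we color all edges from $v$ to $U$.

\smallskip\noindent\textbf{Choosing the replacement.}
Both endpoints of every possible replacement lie within distance $\ell+1$ of $v$. Consider an edge that was uncolored just before this operation and lies within distance $\rho$ of a possible replacement. It is an original edge or the replacement of one, and that original edge lies within distance $2(\ell+1)+\rho=r$ of $v$. So there are at most $N$ such edges. Together they are within distance $\rho$ of at most $N\vol(\rho)<\ell$ edges. We can therefore choose the replacement at distance more than $\rho$ from all previously uncolored edges.

\smallskip\noindent\textbf{Scheduling.}
The operation reads and changes only edges within distance $r$ of $v$. In $O(\log^*n)$ rounds, partition the original edges into a constant number of classes, each with pairwise distances more than $2r+1$. Process the classes in turn. Operations in one class do not interact, so each class takes $O(1)$ rounds.

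At the end, only replacements are uncolored, and they are pairwise at distance more than $\rho\ge0$. In particular, they form a matching. Give them color $\Delta+2$.
\end{proof}

\section{\CONGEST Edge Coloring for All Degrees}\label{sec:main}

\subsection{Main Result}

\thmMain*

\begin{proof}
We may assume $\eps\le1$. Take $d$ and $\Delta_0$ from Theorem~\ref{thm:reduction} for $\eps'=\eps/5$. If $\Delta<\Delta_0$, use Theorem~\ref{thm:bounded} with $\rho=0$. Only finitely many values of $\Delta$ arise here, so the constant in the running time is bounded in terms of $\eps$.

Otherwise, partition the edges by Theorem~\ref{thm:reduction}. Color all parts in parallel by Theorem~\ref{thm:bounded}, each with its own $d+2$ colors. The parts are edge-disjoint and $d$ depends only on $\eps$, so this takes $O(\log n)$ rounds. Since $d\ge1/\eps'$, the number of colors is at most
\[
(1+\eps')\frac\Delta d(d+2)\le(1+\eps')(1+2\eps')\Delta\le(1+\eps)\Delta.\qedhere
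\]
\end{proof}

\subsection{\boldmath$(2\Delta-1)$- and $(2\Delta-2)$-Edge Coloring}

\corGreedy*

\begin{proof}
For $\Delta\ge4$, apply Theorem~\ref{thm:main} with $\eps=1/2$ and note that $\max\{3\Delta/2,\Delta+2\}\le2\Delta-2$. For $\Delta\le3$, the line graph has constant degree at most $2\Delta-2$. It can be colored with $2\Delta-1$ colors in $O(\log^*n)$ rounds~\cite{Linial}.
\end{proof}

\appendix

\section{Further Related Work}

\paragraph{Deterministic algorithms.}
The first polylogarithmic deterministic \LOCAL algorithms below $2\Delta-1$ colors are due to Ghaffari, Kuhn, Maus, and Uitto~\cite{GKMU}. Maus, Nolin, and Schager~\cite{MNS} sped up degree splitting and obtained $(3/2+\eps)\Delta$ colors in $O(\log^2\Delta\log n)$ \LOCAL rounds. Chang and Dolatabadi~\cite{CD} solve the list version with that many colors, for large enough $\Delta$, in $\tilde O(\log^2n)$ rounds. Our results do not cover lists. The algorithms for $\Delta+1$ colors on general graphs~\cite{Bernshteyn,Christiansen,BD,BNN} use multi-step Vizing chains.

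\paragraph{Randomized algorithms.}
Su and Vu~\cite{SV} use $\Delta+2$ colors in $\poly(\Delta,\log n)$ randomized rounds. With $(1+\eps)\Delta$ colors and large enough $\Delta$, randomization allows $\poly\log\log n$ \CONGEST rounds~\cite{HMN}.

\paragraph{Other settings.}
Reserving sparse sets of edges to stop long alternating paths is also a technique in descriptive combinatorics~\cite{CLP}. There, Qian and Weilacher~\cite{QW} proved a Baire measurable version of Vizing's theorem with $\Delta+2$ colors. Unbalanced expanders have been used to derandomize edge coloring in the streaming model~\cite{CCZ}.

\section{Degree Splitting in the \CONGEST Model}\label{app:splitting}

Nothing in this appendix is claimed as new. The first lemma is sinkless orientation~\cite{GS} after splitting vertices; the \CONGEST bound is due to Nolin (see~\cite[Appendix~B]{BMV}). The second follows the path decomposition of~\cite{GHKMSU}.

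\lemClaim*

\begin{proof}
Split every vertex $v$ into $\lfloor\deg(v)/3\rfloor$ copies with three ends each and one copy with the remaining ends. It suffices that every copy of degree $3$ claims one end. Choose $t=O(\log n)$ so that $2^t$ exceeds the number of copies. From now on, ``vertex'' means copy.

For $2t$ rounds, every vertex forwards the least identifier it has seen. In this way $v$ learns the least identifier $\mu(v)$ within distance $2t$, the distance $\tau(v)$ to its owner, and an edge on a shortest path to that owner. If $\tau(v)>0$, then $v$ claims its end of this edge. The pair $(\mu,\tau)$ is lexicographically smaller at the other endpoint, so no edge is claimed twice.

Call the vertices with $\tau(v)=0$ \emph{leaders}. Leaders are more than $2t$ apart, so they can grow disjoint breadth-first trees of depth $t$. Each tree contains a vertex of degree at most $2$, or both ends of a non-tree edge. Otherwise every vertex of depth less than $t$ would have at least two children, and the tree would have at least $2^t$ vertices.

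In $O(t)$ rounds, the leader finds one such witness. It marks either the tree path to the vertex of small degree, or the cycle closed by the non-tree edge together with the tree path to that cycle. The marked vertices drop their earlier claims. Each marked vertex of degree $3$ claims its end of the next marked edge, going away from the leader and then around the cycle. Marked edges have both endpoints marked, so again no edge is claimed twice. Finally, vertices of degree at most $2$ drop their claims.
\end{proof}

\lemSample*

\begin{proof}
Put $\xi=\eta/(6j)$. We first show how to color the edges red and blue so that the two counts at each vertex $v$ differ by at most $\xi\deg(v)+5$.

Maintain a partition of the edges into trails, starting with single edges. View the trails as the edges of a multigraph and apply Lemma~\ref{lem:claim} to it. Every vertex pairs up its claimed ends, leaving at most one unpaired, and joins the two trails of each pair. Each trail has at most one claimed end, so lengths at most double. A vertex with $x$ trail ends is left with $x-2\lfloor x/6\rfloor\le\frac23x+\frac53$ of them.

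After $i$ iterations, $v$ has at most $(2/3)^i\deg(v)+5$ trail ends. Choose a constant $i$ with $(2/3)^i\le\xi$, and color every trail alternately. Only trail ends contribute to the difference at $v$. The trails are edge-disjoint and have length at most $2^i$, so a round on the multigraph takes $O(1)$ rounds in the graph.

Now keep the red edges and repeat, $j$ times in all. Each repetition changes a degree $x$ to a value between $\frac{1-\xi}2x-\frac52$ and $\frac{1+\xi}2x+\frac52$. Summing the geometric series, the final degree of $v$ lies between
\[
(1-\xi)^jp\deg(v)-5\qquad\text{and}\qquad(1+\xi)^jp\deg(v)+\frac5{1-\xi}.
\]
The lemma follows, since $(1-\xi)^j\ge1-\eta$, $(1+\xi)^j\le1+\eta$, and $\xi\le1/6$.
\end{proof}

\begin{thebibliography}{99}\small
\bibitem{BBKO} A. Balliu, S. Brandt, F. Kuhn, D. Olivetti. Distributed edge coloring in time polylogarithmic in $\Delta$. PODC 2022.
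\bibitem{Bernshteyn} A. Bernshteyn. A fast distributed algorithm for $(\Delta+1)$-edge-coloring. \emph{J. Combin. Theory Ser. B}, 2022.
\bibitem{BD} A. Bernshteyn, A. Dhawan. Fast algorithms for Vizing's theorem on bounded degree graphs. \emph{J. Combin. Theory Ser. B}, 2025.
\bibitem{BMV} J. Blikstad \textcircled{r} Y. Maus \textcircled{r} T. de Vos. Deterministic edge coloring with few colors in CONGEST. arXiv:2603.02689, 2026.
\bibitem{BBN} Y. Bourreau, S. Brandt, A. Narayanan. Fast distributed $(\Delta+1)$-edge coloring in bipartite graphs. arXiv:2610.22690, 2026.
\bibitem{BMNSU} S. Brandt, Y. Maus, A. Narayanan, F. Schager, J. Uitto. On the locality of Hall's theorem. SODA 2025.
\bibitem{BNN} S. Brandt, A. Narayanan, A. Nolin. A fast deterministic algorithm for $(\Delta+1)$-edge coloring in CONGEST. arXiv:2608.19184, 2026.
\bibitem{BMRV} H. Buhrman, P. B. Miltersen, J. Radhakrishnan, S. Venkatesh. Are bitvectors optimal? \emph{SIAM J. Comput.}, 2002.
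\bibitem{CD} Y.-J. Chang, N. Dolatabadi. Introvert clustering for distributed graph algorithms. arXiv:2609.10044, 2026.
\bibitem{CHLPU} Y.-J. Chang, Q. He, W. Li, S. Pettie, J. Uitto. Distributed edge coloring and a special case of the constructive Lov\'asz local lemma. \emph{ACM Trans. Algorithms}, 2020.
\bibitem{CCZ} S. Chechik, H. Chen, T. Zhang. Improved streaming edge coloring. arXiv:2504.16470, 2025.
\bibitem{Christiansen} A. B. G. Christiansen. The power of multi-step Vizing chains. STOC 2023.
\bibitem{CLP} E. Cs\'oka, G. Lippner, O. Pikhurko. K\H{o}nig's line coloring and Vizing's theorems for graphings. \emph{Forum Math. Sigma}, 2016.
\bibitem{EFK} A. Ehrenfeucht, V. Faber, H. A. Kierstead. A new method of proving theorems on chromatic index. \emph{Discrete Math.}, 1984.
\bibitem{FGK} M. Fischer, M. Ghaffari, F. Kuhn. Deterministic distributed edge-coloring via hypergraph maximal matching. FOCS 2017.
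\bibitem{GG} M. Ghaffari, C. Grunau. Near-optimal deterministic network decomposition and ruling set, and improved MIS. FOCS 2024.
\bibitem{GHKMSU} M. Ghaffari, J. Hirvonen, F. Kuhn, Y. Maus, J. Suomela, J. Uitto. Improved distributed degree splitting and edge coloring. \emph{Distributed Comput.}, 2020.
\bibitem{GKMU} M. Ghaffari, F. Kuhn, Y. Maus, J. Uitto. Deterministic distributed edge-coloring with fewer colors. STOC 2018.
\bibitem{GS} M. Ghaffari, H.-H. Su. Distributed degree splitting, edge coloring, and orientations. SODA 2017.
\bibitem{HMN} M. M. Halld\'orsson, Y. Maus, A. Nolin. Fast distributed vertex splitting with applications. DISC 2022.
\bibitem{JMS} M. Jakob, Y. Maus, F. Schager. Towards optimal distributed edge coloring with fewer colors. DISC 2025.
\bibitem{Linial} N. Linial. Locality in distributed graph algorithms. \emph{SIAM J. Comput.}, 1992.
\bibitem{MNS} Y. Maus, A. Nolin, F. Schager. Fast deterministic distributed degree splitting. arXiv:2604.00724, 2026.
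\bibitem{McD} C. McDiarmid. On the method of bounded differences. \emph{Surveys in Combinatorics}, 1989.
\bibitem{QW} L. Qian, F. Weilacher. Descriptive combinatorics, computable combinatorics, and ASI algorithms. Preprint, 2022.
\bibitem{SV} H.-H. Su, H. T. Vu. Towards the locality of Vizing's theorem. STOC 2019.
\bibitem{UW} E. Upfal, A. Wigderson. How to share memory in a distributed system. \emph{J. ACM}, 1987.
\bibitem{Vizing} V. G. Vizing. On an estimate of the chromatic class of a $p$-graph. \emph{Diskret. Analiz}, 1964.
\end{thebibliography}

\end{document}
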